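\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=25mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{itemsep=0.2em,topsep=0.4em}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Db}{D^b}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Kos}{\operatorname{Kos}}
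\newcommand{\cone}{\operatorname{cone}}
\newcommand{\RG}{R\Gamma}
\newcommand{\Cech}{\check C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\sH}{\mathsf H}

\title{Rational Singularities and Infinitely Generated Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the category of bounded coherent complexes on a resolution
whose derived direct image vanishes.
Over every field $k$ of characteristic zero, we construct an isolated
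rational singularity for which this kernel is not finitely generated,
whichever resolution is chosen. In fact it has no generating set of
cardinality less than that of $k$.
This answers in the negative the question of a single generator that
Efimov attached to the Bondal--Orlov localization conjecture.
We also show that the quotient by the kernel has an object whose
endomorphism algebra contains the local ring of a point on a line.
Over the complex numbers, the quotient is therefore not equivalent to the
derived category of any variety.
The proof twists the functor of global sections by solutions of a
quadratic difference equation.
\end{abstract}

\section{Introduction}

Bondal and Orlov proposed to describe the derived category of a variety
$X$ with rational singularities by means of a resolution $\pi:Y\to X$
\cite[Section~5]{BO}. Put
\[
 \Ker(\pi_*)=\{F\in\Db(Y)\mid R\pi_*F=0\},\qquad
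 \cQ(\pi)=\Db(Y)/\Ker(\pi_*).
\]
Their localization conjecture says that $\cQ(\pi)\to\Db(X)$ is an
equivalence. Efimov raised a second problem: to show that $\Ker(\pi_*)$
is generated by a single object
\cite[Conjecture~1.9 and the paragraph following it]{Efimov}.
Together, the two statements would make any smooth compactification of
$Y$ into a smooth categorical compactification of $\Db(X)$.
This paper is about the second problem.

The localization conjecture is known for resolutions with
one-dimensional fibers \cite{BKS}, for cones over projectively normal
Fano varieties \cite{Efimov,KS}, and for quotient singularities
\cite{PS}. Recent preprints establish it for threefolds \cite{SS} and
for singularities of klt type \cite{klt}. Whenever it holds, the kernel
has a single generator (Remark~\ref{rem:positive}). For arbitrary
rational singularities, Mauri and Shinder proved that the image of
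$R\pi_*$ generates $\Db(X)$ \cite{MS}.

We show that in general the kernel is as far from finitely generated as
the ground field allows.

\begin{theorem}[Generators of the kernel]\label{thm:main}
Let $k$ be a field of characteristic zero. There is a projective
$k$-variety $X$ with rational singularities, smooth outside one point,
with the following property. For every resolution $\pi:Y\to X$, every
set of objects generating $\Ker(\pi_*)$ as a thick subcategory has
cardinality at least $|k|$. In particular, $\Ker(\pi_*)$ is not generated
by a single object.
\end{theorem}

Thus $R\pi_*$ cannot be made conservative by killing finitely many
objects. Over $\mathbb C$, countably many do not suffice either.

The missing objects are cones of polynomials in one endomorphism.
Our second result describes this endomorphism in the quotient.

\begin{theorem}[The quotient category]\label{thm:quotient}
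Let $X$ be the variety of Theorem~\ref{thm:main}, with singular point
$x$, and let $\pi$ be any resolution. There are an object $Q$ of
$\cQ(\pi)$ and an endomorphism $\vartheta$ of $Q$ such that
$R\pi_*Q\simeq k(x)$ and $R\pi_*\vartheta=0$, and such that
$T\mapsto\vartheta$ defines an embedding of $k$-algebras
\[
 k[T]_{(T)}\hookrightarrow\End_{\cQ(\pi)}(Q).
\]
\end{theorem}

Either theorem contradicts the localization conjecture. They say more
than that the comparison functor fails to be an equivalence. For
uncountable $k$, no $k$-linear functor at all identifies $\cQ(\pi)$ with
the derived category of a variety, and $\cQ(\pi)$ is not homotopically
finitely presented (Corollary~\ref{cor:size}).
Our examples have large dimension, and we do not determine the smallest
dimension in which these phenomena occur.

The proof rests on a difference equation
\[
 t=\pm(\sigma^2t-t)^2\pm(\sigma^{-2}t-t)^2.
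\]
We build a resolution on which every solution $t$, in any algebra with
an automorphism $\sigma$, gives a twisted functor of global sections
sending $\vartheta$ to multiplication by $\pm t$.
One solution lies in the maximal ideal of a valuation ring, and its
functor kills the whole kernel after passing to a skew field.
Given one object of the kernel, we then specialize to a solution in
sequences. The new functor still kills that object, but no longer kills
the whole kernel.

Several ingredients have classical antecedents. Rings with an idempotent
ideal inside the radical were used by Keller against the telescope
conjecture \cite{Keller}, and equations expressing a radical element in
higher-order terms of itself go back to S\k{a}siada \cite{SC}.
Ranks over skew fields are studied for triangulated categories in
\cite{CL}. The dimension count over uncountable fields is Amitsur's
\cite{Amitsur}. For countable fields we use the difference
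Nullstellensatz of Ovchinnikov, Pogudin, and Scanlon \cite{OPS}.

Section~\ref{sec:realization} attaches a rational singularity to a small
nilpotent algebra of complexes.
Section~\ref{sec:equation} chooses this algebra and derives the
difference equation.
Section~\ref{sec:twist} defines the twisted functors and the endomorphism
$\vartheta$.
Section~\ref{sec:kernel} proves the two theorems, and
Section~\ref{sec:consequences} collects consequences and questions.

\section*{Notations and assumptions}

The ground field $k$ has characteristic zero. A variety is an integral
separated $k$-scheme of finite type, and a resolution is a proper
birational morphism from a smooth variety.

Complexes are graded cohomologically. We write $\Db(Y)$ for the bounded
derived category of coherent sheaves, and $\Db_E(Y)$ for the subcategory
supported on a closed subset $E$. By the Artin--Rees lemma, the latter
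is the bounded derived category of the coherent sheaves supported on
$E$. The thick subcategory generated by $G$ is $\langle G\rangle$.
Tensor products and restrictions of perfect complexes are derived.
Sheaves on a scheme affine over $B$ are identified with their direct
images on $B$. Dg algebras need not have a unit.

A \emph{difference algebra} is a commutative $k$-algebra with a
$k$-algebra automorphism $\sigma$. The symbol $\pm$ denotes a sign
depending only on the conventions for shifts and products. No argument
depends on the values of these signs.

\section{Two-step algebras and rational singularities}
\label{sec:realization}

Let $C=\PP^1$ have coordinates $(\xi:\eta)$, and let $Z$ be the total
space of $\cO_C(-2)^{\oplus2}$, with fiber coordinates $y_1,y_2$.
The graded ring $S=\Gamma(Z,\cO_Z)$ is generated by the six elements
\begin{equation}\label{eq:generators}
 y_j\xi^2,\qquad y_j\xi\eta,\qquad y_j\eta^2\qquad(j=1,2)
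\end{equation}
of degree one. They generate a maximal ideal $\fm$, and $\fm\cO_Z$ is the
ideal of the zero section $C$. The threefold $Z$ is projective over $S$,
it is covered by two affine opens, and $\RG(Z,\cO_Z)=S$.

\subsection{Models by vector bundles}

\begin{definition}\label{def:two-step}
A \emph{two-step algebra} consists of perfect complexes $M_1,M_2$ on $Z$,
with Tor-amplitude in degrees $\geq1$, and morphisms
\[
 \theta:M_1\longrightarrow M_2[1],\qquad
 \nu:M_1\otimes M_1\longrightarrow M_2
\]
in $\Db(Z)$. Its \emph{product} is $\mu=\nu+\nu\circ\mathrm{swap}$.
It is \emph{acyclic} if $\RG(Z,\theta)$ is an isomorphism.
\end{definition}

Fix an acyclic two-step algebra for the rest of this section. We first
replace its complexes by vector bundles. As in Beilinson's description of
$\Db(\PP^N)$, a class of degree $i$ is carried by $\Omega^i_{\PP^N}$.

\begin{lemma}\label{lem:bundles}
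For large $N$, put $B_0=Z\times\PP^N$, with projection $b:B_0\to Z$.
There are an exact sequence of vector bundles
$0\to V_2\to I\to V_1\to0$ on $B_0$, a symmetric map
$\mu_V:V_1\otimes V_1\to V_2$, and morphisms
$\varphi_i:b^*M_i\to V_i$ in $\Db(B_0)$ such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item the adjoints $M_i\to Rb_*V_i$ are isomorphisms;
\item the $\varphi_i$ intertwine $\pm\theta$ with the connecting morphism
$V_1\to V_2[1]$, and $\mu$ with $\mu_V$.
\end{enumerate}
In particular, $\RG(B_0,I)=0$.
\end{lemma}

\begin{proof}
Represent $M_1,M_2$ by bounded complexes of vector bundles in nonnegative
degrees. A morphism in $\Db(Z)$ between bounded complexes of vector
bundles becomes a chain map after resolving its source. By dualizing, it
also becomes a chain map after composing with a quasi-isomorphism from
its target to another such complex. Apply this to
$(\theta[-1],\nu):M_1[-1]\oplus(M_1\otimes M_1)\to M_2$, and then apply
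$\tau_{\geq0}$ to the new target. Its terms remain locally free by the
assumption on Tor-amplitude. We may thus assume that $\theta$ and $\nu$
are chain maps. Then $\mu$ is a graded symmetric chain map, and $\theta$
defines a degreewise split extension
$0\to M_2\to J\to M_1\to0$. Take $N$ so that these complexes lie in
degrees $[0,N]$.

Let $\cT$ be the Koszul algebra of $\cO(-1)^{N+1}\to\cO$ on $\PP^N$.
It is acyclic, and $\cT^{-j}$ is a sum of copies of $\cO(-j)$.
For a complex $F$ of vector bundles on $Z$ in degrees $[0,N]$, let $V(F)$
be the sheaf of degree-zero cycles of $F\boxtimes\cT$. We have maps
\[
 b^*F\longrightarrow(F\boxtimes\cT)^{\geq0}\longleftarrow V(F),
\]
where the middle term is the brutal truncation. Since $F\boxtimes\cT$ is
bounded and acyclic, $V(F)$ is a vector bundle, the second map is a
quasi-isomorphism, and $V$ is exact. The cokernel of the first map
involves only the twists $\cO(-j)$ with $1\leq j\leq N$, so it is killed
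by $Rb_*$. Put $V_i=V(M_i)$ and $I=V(J)$. The map $\mu$ and the product
of $\cT$ give $\mu_V$, compatibly with both displayed maps.
\end{proof}

We regard $I$ as a commutative algebra with product
$I\otimes I\to V_1\otimes V_1\to V_2\subset I$, written $v*v'$.
It has the multiplicative filtration with $F^iI=I$ for $i\leq1$,
$F^2I=V_2$, and $F^3I=0$.

\subsection{A twisted Koszul algebra}

The scheme $\Spec(\cO_{B_0}\oplus I)$ has no higher cohomology, but it
need not be a local complete intersection. We replace it by a Koszul
algebra with the same cohomology.

Let $e$ be a variable of weight one, and form the Rees algebra
\[
 \tilde I=\bigoplus_{j\geq-2}(F^{-j}I)\,e^j\subset I[e^{\pm1}].
\]
Locally it is the free $\cO_{B_0}[e]$-module on
$V_1e^{-1}\oplus V_2e^{-2}$. Taking symmetric powers over $\cO_{B_0}[e]$,
let $\cK$ be the Koszul algebra over $\Sym\tilde I$ of the equations
\begin{equation}\label{eq:quadrics}
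 \Sym^2\tilde I\longrightarrow\Sym\tilde I,\qquad
 vv'\longmapsto vv'-v*v'.
\end{equation}
It is bounded, lies in cohomological degrees $\leq0$, and is graded by
weight. Its cohomology is finite over
$\cH^0(\cK)=\cO_{B_0}[e]\oplus\tilde I$, hence over $\cO_{B_0}[e]$.
Consequently $\cK/e\cK$ and $\cK/e^3\cK$ have coherent cohomology on
$B_0$. Choose $M\geq1$ such that the weight $j$ part of $\cK/e^3\cK$ is
acyclic whenever $|j|>M$. Put
\[
 B=B_0\times\PP^M\times\PP^M,\qquad \cL=\cO(1,-1),
\]
and let $c:B\to Z$ be the projection. We have
\begin{equation}\label{eq:L-acyclic}
 \RG(\PP^M\times\PP^M,\cL^j)=0\qquad(0<|j|\leq M).
\end{equation}
For a sheaf $\cG=\bigoplus_j\cG_j$ on $B_0$ graded by weight, put
$\cG^\cL=\bigoplus_j\cG_j\boxtimes\cL^j$. This operation is exact and
symmetric monoidal. We keep the names $V_i$, $I$, $\varphi_i$ for the
pullbacks to $B$.

\begin{lemma}\label{lem:weight-zero}
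Let $\cD$ be the weight-zero part of $(\cK/e^3\cK)^\cL$, and let
$\cD_+$ be its ideal of multiples of $e$. There is a surjection of dg
algebras $\cD_+\to I$ whose kernel is a bounded acyclic complex of vector
bundles annihilated by $\cD_+$. Moreover,
\[
 \RG\bigl(B,(\cK/e^3\cK)^\cL\bigr)\simeq S.
\]
\end{lemma}

\begin{proof}
The weight-zero part of $\cK$ is the Koszul algebra of the equations
$vv'-v*v'$ over $\Sym I$. Reduction modulo $e^3$ kills the third step of
the filtration induced by $F$. Hence
\[
 \cD=\bigl[\,\Sym^2V_1\xrightarrow{(0,\,-\mu_V,\,1)}
       \cO_B\oplus I\oplus\Sym^2V_1\,\bigr]
\]
in degrees $-1$ and $0$, and $\cD_+$ omits the summand $\cO_B$.
The surjection is $(1,\mu_V)$. Its kernel consists of two copies of
$\Sym^2V_1$ in the second step of the filtration, joined by an
isomorphism. This gives the first assertion. Nonzero weights have no
cohomology on $B$, by \eqref{eq:L-acyclic} and the choice of $M$.
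Weight zero contributes $\RG(B,\cO_B\oplus I)=S$.
\end{proof}

\subsection{The resolution}

Fix $n\geq1$ and generators $f=(f_1,\dots,f_l)$ of $\fm^n$. Put
\[
 \cC_0=(\cK/e^3\cK)^\cL\otimes_S\Kos(f).
\]
Let $B_e=\Spec_B(\cO_{B_0}[e])^\cL$ and
$B'=\Spec_B(\Sym\tilde I)^\cL$. Then $B_e\to B$ is a line bundle and
$B'\to B_e$ is a vector bundle. The three families of equations $e^3$,
\eqref{eq:quadrics}, and $f$ form a map
\[
 s:\cF\longrightarrow\cO_{B'},\qquad
 \cF=(\cL^3\otimes\cO_{B_e})\oplus(\Sym^2\tilde I)^\cL
      \oplus\cO_{B_e}^{\,l},
\]
from a vector bundle on $B_e$.

Let $\cO_B(1)$ be very ample over $S$. By Serre's theorems we can choose
$m\geq1$ with the following two properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $0\leq j\leq2$, $d\geq m$, and every cohomology sheaf $\cH$ of
$\cC_0/e\cC_0$, the sheaf $\cH\otimes\cL^j(d)$ has no higher cohomology
on $B$ and no higher direct images under $c$.
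\item The bundles $\cL^{-3}(m)$ on $B$ and $\cF^\vee(m)$ on $B_e$ are
globally generated.
\end{enumerate}
By (b), for some $U=\cO_B(m)^{\oplus r}$ there is a locally split
injection $\iota:\cF\to U\otimes\cO_{B_e}$. We take it to be a direct sum
of injections of the three summands, the first of which is pulled back
from $B$.

\begin{definition}\label{def:Y}
Let $Y\subset B'\times_B\Spec_B\Sym U$ be the zero scheme of $s-\iota$.
Put $X_0=\Spec\Gamma(Y,\cO_Y)$, and let $\pi:Y\to X_0$ be the natural map.
\end{definition}

Since $\iota$ is locally split, $s-\iota$ is transverse to zero and $Y$
is an affine bundle over $B'$. So $Y$ is a smooth variety.
Setting $e$, $\tilde I$, and $U$ equal to zero embeds
$c^{-1}(V(\fm^n))$ in $Y$. The reduced zero scheme of $U$ in $Y$ is
\[
 E=c^{-1}(C)=\PP^1\times\PP^N\times\PP^M\times\PP^M.
\]

Impose the first equation of $s-\iota$ strictly, and take the Koszul
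algebra of the others. This gives a sheaf of dg algebras $\cC$ on $B$
with a quasi-isomorphism $\cC\to\cO_Y$. The first equation is monic of
degree three in $e$. So the terms of $\cC$ are flat over $\Sym U$, and
$\cC/U\cC=\cC_0$. Define dg ideals
\[
 \cN_{3d+j}=e^jU^d\cC+U^{d+1}\cC\qquad(d\geq0,\ 0\leq j\leq2).
\]
They satisfy $\cN_3=U\cC$ and $\cN_1\cN_i\subset\cN_{i+1}$, and $\cD_+$
is a dg subalgebra of $\cN_1/\cN_3$. The successive quotients are the
bounded complexes of flat $\cO_B$-modules
$(\cC_0/e\cC_0)\otimes\cL^j\otimes\Sym^dU$. By (a),
\begin{equation}\label{eq:connective}
 \RG(B,\cN_i/\cN_{i+1})\quad\text{and}\quad Rc_*(\cN_i/\cN_{i+1})
 \quad\text{lie in degrees }\leq0\qquad(i\geq3).
\end{equation}

\begin{proposition}\label{prop:rational}
The scheme $X_0$ is a normal affine variety with rational singularities.
The map $\pi$ is projective, contracts $E$ to a $k$-point $x$, and
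restricts to an isomorphism $Y\setminus E\to X_0\setminus\{x\}$.
\end{proposition}

\begin{proof}
The equations show that $\cO_Y$ is generated over $\Sym U$ by the
products of $1,e,e^2$ with $1$ and with local generators of $\tilde I$.
Thus $Y$ is finite over $\Spec_B\Sym U$. The latter is projective over
$W=\Spec\Sym_S\Gamma(B,U)$, because $U$ is globally generated.
Off the zero section, the map to $W$ is injective on geometric points.
Indeed, the image of a point over $b\in B$ is a tuple of multiples of the
evaluation at $b$ on $\Gamma(B,\cO_B(m))$, not all zero, and $\cO_B(m)$
is very ample.

It follows that $Y\to W$ is projective and is finite over the complement
of the closed set defined by $\Gamma(B,U)$. The preimage of that set is
$E$. Since $E\neq Y$ is projective over $k$ with $\Gamma(E,\cO_E)=k$,
Stein factorization gives all the assertions except rationality.

For $i>0$, the module $H^i(Y,\cO_Y)$ has finite length and is supported
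at $x$. The theorem on formal functions gives
\[
 H^i(Y,\cO_Y)=\lim_dH^i(Y,\cO_Y/U^d\cO_Y)
             =\lim_dH^i(B,\cC/U^d\cC).
\]
For the second equality, the negative cohomology sheaves of
$\cC/U^d\cC$ are Tor sheaves of the coherent $\Sym U$-module $\cO_Y$.
They are pro-zero in $d$ by the Artin--Rees lemma.
By Lemma~\ref{lem:weight-zero}, $\RG(B,\cC_0)\simeq\Kos(f)$ lies in
degrees $\leq0$. Together with \eqref{eq:connective}, this shows that
every term of the last limit vanishes.
\end{proof}

In particular, $\Ker(\pi_*)$ is contained in $\Db_E(Y)$, and consists of
the objects with $\RG(Y,F)=0$.

\section{Periodic complexes and a difference equation}
\label{sec:equation}

\subsection{The periodic complex}

For a difference algebra $A$, put
\[
 \Lambda^0_A=A[z^{\pm1};\sigma],\qquad
 \Lambda_A=\Lambda^0_A[u^{\pm1}],\qquad
 x_1=zu,\quad x_2=z^{-1}u.
\]
Here $za=\sigma(a)z$. The variable $u$ has degree one and commutes with
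$\Lambda_A^0$. We regard $\Lambda_A$ as a dg algebra with zero
differential. The matrices
\[
 \Phi_j=y_j\begin{pmatrix}\xi\eta&-\xi^2\\ \eta^2&-\xi\eta\end{pmatrix}
 \in\operatorname{Mat}_2(S)
\]
satisfy $\Phi_i\Phi_j=0$ for all $i,j$. Hence
$\Phi=\Phi_1x_1+\Phi_2x_2$ has square zero.

\begin{definition}\label{def:periodic}
Let $\Pi_A$ be the right dg $\Lambda_A$-module $S^2\otimes_k\Lambda_A$
whose differential is left multiplication by $\Phi$.
For an ideal $\fn\subset A$ with $\sigma\fn=\fn$, let
\[
 \Theta_\fn=\operatorname{Mat}_2(S\otimes_k\fn\Lambda_A),\qquad
 \cE_\fn=\tau_{\leq0}(\cO_Z\otimes_S\Theta_\fn),
\]
where the differential is the graded commutator $[\Phi,-]$.
The case $\fn=A$ is allowed.
\end{definition}

Thus $\cE_\fn$ is a sheaf of dg algebras in degrees $\leq0$ acting on
$\cO_Z\otimes_S\Pi_A$.
The complexes $\Pi_A$ and $\Theta_\fn$ are unbounded, but their terms are
free over $S$. Termwise tensor product with them therefore preserves
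quasi-isomorphisms between \emph{bounded} complexes of $S$-modules.
This is how we always interpret $-\otimes_S\Pi_A$ and
$-\otimes_S\Theta_\fn$. For $F\in\Db(Z)$, a finite \v Cech complex gives
\begin{equation}\label{eq:projection}
 \RG(Z,F\otimes_S\Theta_\fn)\simeq\RG(Z,F)\otimes_S\Theta_\fn,
\end{equation}
and similarly for $\Pi_A$.

\begin{lemma}\label{lem:chi}
There are classes $\chi_1,\chi_2\in\Ext^2_S(k,k)$ such that, for all $A$
and $\fn$, the class $\chi_j$ acts on $k\otimes_S\Pi_A=\Lambda_A^{\oplus2}$
as $\pm x_j^2$, and on
$k\otimes_S\Theta_\fn=\operatorname{Mat}_2(\fn\Lambda_A)$ as
$\pm[x_j^2,-]$.
\end{lemma}

\begin{proof}
Map $S$ to $k[\epsilon]/\epsilon^2$ by sending $y_j\xi\eta$ to $\epsilon$
and the other generators \eqref{eq:generators} to zero. This defines a
class in $\Ext^1_S(k,k)$. Let $\chi_j$ be its square.
The image of $\Phi$ is $\epsilon hx_j$, where
$h=\operatorname{diag}(1,-1)$. So the two connecting maps are $hx_j$ and
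$[hx_j,-]$. Their squares are $x_j^2$ and $[x_j^2,-]$.
\end{proof}

\subsection{The choice of a two-step algebra}

\begin{lemma}\label{lem:P}
There are an object $P\in\Db_C(Z)$ with Tor-amplitude in degrees
$\geq-4$ and morphisms
\[
 p_0:P\longrightarrow\cO_C,\qquad p_1,p_2:P\longrightarrow\cO_C[2]
\]
such that $\RG(p_0)$ is an isomorphism onto $k$, and
$\RG(p_j)=\chi_j\circ\RG(p_0)$ for $j=1,2$.
\end{lemma}

\begin{proof}
Let $\cH^i$ be the cohomology sheaves of $P_\infty=\cO_Z\otimes^L_Sk$.
Then $\cH^0=\cO_C$, and $\RG(Z,P_\infty)=k$ by the projection formula.
Since $Z$ is covered by two affine opens, there are exact sequences
\[
 0\to H^1(Z,\cH^{i-1})\to H^i(Z,P_\infty)\to H^0(Z,\cH^i)\to0.
\]
They show that $\RG(Z,\cH^i)=0$ for $i<0$.
Put $P=\tau_{\geq-2}P_\infty$, and let $p_0$ be the map to $\cH^0$.
Both $P_\infty\to P$ and $p_0$ induce isomorphisms on $\RG$.
The morphism $P_\infty\to\cO_C[2]$ adjoint to $\chi_j$ factors through
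$P$ for degree reasons, and this gives $p_j$.

None of the $\cH^i$ has a nonzero subsheaf of finite length. By the
Auslander--Buchsbaum formula, they have local projective dimension at
most two on the threefold $Z$. This gives the bound on Tor-amplitude.
\end{proof}

From now on we use the acyclic two-step algebra
\[
 M_1=P[-5],\qquad M_2=\cO_C[-6],\qquad\theta=p_0[-5],
\]
\[
 \nu:M_1\otimes M_1\xrightarrow{p_1\otimes p_2}
 \cO_C[-3]\otimes\cO_C[-3]\xrightarrow{\mathrm{mult}}\cO_C[-6].
\]
Choose $n$ so large that $P$, and roofs representing $p_0,p_1,p_2$,
consist of bounded complexes of coherent sheaves killed by $\fm^n$.
Let $\pi:Y\to X_0$ be the corresponding resolution of
Definition~\ref{def:Y}.

\subsection{The obstruction class}

Since $M_i$ has Tor-amplitude in degrees $\geq1$, its tensor product with
$\tau_{\geq1}(\cO_Z\otimes_S\Theta_\fn)$ lies in degrees $\geq2$.
By \eqref{eq:projection} and Lemma~\ref{lem:P}, we obtain an isomorphism
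and an injection
\begin{align}
 H^1(Z,M_1\otimes\cE_\fn)&\xrightarrow{\ \sim\ }
 H^1(Z,M_1\otimes_S\Theta_\fn)
 =\operatorname{Mat}_2(\fn\Lambda_A^0)\,u^{-4},\label{eq:H1}\\
 H^2(Z,M_2\otimes\cE_\fn)&\hookrightarrow
 H^2(Z,M_2\otimes_S\Theta_\fn)
 =\operatorname{Mat}_2(\fn\Lambda_A^0)\,u^{-4}.\label{eq:H2}
\end{align}
For $t\in\fn$, let $a_t$ correspond under \eqref{eq:H1} to the scalar
matrix $tu^{-4}$. We also write $\cE_\fn$ for $c^*\cE_\fn$, and put
$\bar a_t=\varphi_1(a_t)\in H^1(B,V_1\otimes\cE_\fn)$.
Let $\partial$ be the connecting map of $0\to V_2\to I\to V_1\to0$.

\begin{lemma}\label{lem:obstruction}
There are signs $\varepsilon_1,\varepsilon_2$, independent of $A$ and
$\fn$, with the following property. If $t\in\fn$ satisfies
\begin{equation}\label{eq:difference}
 t=\varepsilon_1(\sigma^2t-t)^2+\varepsilon_2(\sigma^{-2}t-t)^2,
\end{equation}
then $\partial\bar a_t+\mu_V(\bar a_t\cup\bar a_t)=0$ in
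$H^2(B,V_2\otimes\cE_\fn)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bundles}, the class in question is the image under
$\varphi_2$ of
\[
 o=\pm\theta(a_t)+\mu(a_t\cup a_t)\in H^2(Z,M_2\otimes\cE_\fn).
\]
We compute $o$ through \eqref{eq:H2}. Put $w=tu^{-4}$. Then
$\theta(a_t)=\pm w$, and $p_j(a_t)=\pm[x_j^2,w]$ by
Lemmas~\ref{lem:chi} and~\ref{lem:P}. Since $\Phi$ vanishes on $C$, the
cup product on $H^*(Z,\cO_C\otimes_S\Theta_\fn)$ is the product of
$\operatorname{Mat}_2(\fn\Lambda_A)$. Commutativity of $\cO_C$ gives
$\nu\circ\mathrm{swap}=\pm\mathrm{mult}\circ(p_2\otimes p_1)$. Therefore
\[
 o=\pm w\pm[x_1^2,w][x_2^2,w]\pm[x_2^2,w][x_1^2,w].
\]
Now $[x_1^2,w]=(\sigma^2t-t)z^2u^{-2}$ and
$[x_2^2,w]=(\sigma^{-2}t-t)z^{-2}u^{-2}$. The two products are
$-(\sigma^2t-t)^2u^{-4}$ and $-(\sigma^{-2}t-t)^2u^{-4}$.
So $o=0$ is an equation of the form \eqref{eq:difference}.
\end{proof}

\section{Twisted global sections}\label{sec:twist}

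We twist \v Cech complexes by Maurer--Cartan elements, in the manner of
the twisting cochains of Toledo and Tong \cite{TT}.

\subsection{Twisting data}

Fix a finite ordered affine cover of $B$, and write $\Cech(\cG)$ for the
total \v Cech complex of a complex $\cG$ of quasi-coherent sheaves.
If $\cG$ is a sheaf of dg algebras, then $\Cech(\cG)$ is a dg algebra
under the cup product. A Maurer--Cartan element is an element $\alpha$
of degree one with $d\alpha+\alpha^2=0$.

We use the usual lifting criterion. Let $\cG'\to\cG$ be a surjection
whose kernel $\mathcal J$ is annihilated by $\cG'$ on both sides. If
$\alpha'$ is any lift of a Maurer--Cartan element $\alpha$, then
$d\alpha'+\alpha'^2$ is a cocycle in $\Cech(\mathcal J)$. Adding
$\beta\in\Cech(\mathcal J)^1$ to $\alpha'$ changes it by $d\beta$.
So $\alpha$ has a Maurer--Cartan lift exactly when this cocycle is zero
in $H^2(B,\mathcal J)$.

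\begin{definition}\label{def:datum}
Let $t\in A$ and $i\geq3$. A \emph{twisting datum of level $i$ with
parameter $t$} is a Maurer--Cartan element
\[
 \alpha_i\in\Cech\bigl((\cN_1/\cN_i)\otimes\cE_A\bigr)
\]
whose reduction modulo $\cN_3$ lies in $\Cech(\cD_+\otimes\cE_A)$ and
maps, under $\cD_+\to I\to V_1$, to a cocycle representing $\bar a_t$.
A \emph{twisting datum} is a compatible sequence $(\alpha_i)_{i\geq3}$.
\end{definition}

\begin{proposition}\label{prop:datum}
Every twisting datum of level $i\geq3$ extends to a twisting datum.
If $t\in\fn$ satisfies \eqref{eq:difference}, there is a twisting datum
with parameter $t$ that comes from Maurer--Cartan elements with
coefficients in $\cE_\fn$.
\end{proposition}

\begin{proof}
The quotients of the filtration $\cN_\bullet$ are flat. So the
obstruction to passing from level $i$ to level $i+1$, with coefficients
in $\cE_\fn$, lies in
\[
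 H^2\bigl(B,(\cN_i/\cN_{i+1})\otimes\cE_\fn\bigr)
 =H^2\bigl(Z,Rc_*(\cN_i/\cN_{i+1})\otimes^L\cE_\fn\bigr).
\]
By \eqref{eq:connective}, the complex on $Z$ lies in degrees $\leq0$.
As $Z$ is covered by two affine opens, the group vanishes.
Taking $\fn=A$ proves the first assertion.

For the second it remains to construct level three. The product on $V_1$
is zero, so a cocycle representing $\bar a_t$ is a Maurer--Cartan
element. The obstruction to lifting it to $I\otimes\cE_\fn$ is
$\partial\bar a_t+\mu_V(\bar a_t\cup\bar a_t)$, which vanishes by
Lemma~\ref{lem:obstruction}. It lifts further to $\cD_+\otimes\cE_\fn$ by
Lemma~\ref{lem:weight-zero}.
\end{proof}

\subsection{The twisted functor}

Fix a twisting datum over $A$. Let $F$ be a bounded complex of coherent
sheaves on $Y$ supported on $E$. Through $\cC\to\cO_Y$, it is a dg module
over $\cC/\cN_i$ for large $i$. Define a right dg $\Lambda_A$-module by
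\begin{equation}\label{eq:H}
 \sH_A(F)=\bigl(\Cech(F\otimes_S\Pi_A),\ d+\alpha_i\bigr).
\end{equation}
This does not depend on $i$. It is a dg functor of $F$ that preserves
short exact sequences. It therefore sends bounded acyclic complexes to
acyclic modules, and defines a $k$-linear triangulated functor
$\sH_A:\Db_E(Y)\to D(\Lambda_A)$.

Call $F$ \emph{untwisted} if its terms are killed by $\cN_3$ and by
$\cD_+$. For such complexes, naturally in maps between them,
\begin{equation}\label{eq:untwisted}
 \sH_A(F)=\RG(Y,F)\otimes_S\Pi_A.
\end{equation}

\begin{lemma}\label{lem:finite}
The module $\sH_A(F)$ is homotopy equivalent to $\Lambda_A^{\oplus d}$
with differential $u\delta$, for some $d\geq0$ and some
$\delta\in\operatorname{Mat}_d(\Lambda_A^0)$ with $\delta^2=0$.
It is homotopically projective, and its formation commutes with maps of
difference algebras.
\end{lemma}

\begin{proof}
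The ideals $\cN_1$ and $\fm$ act nilpotently on $F$. So $F$ has a finite
filtration whose quotients $F'$ are killed by both. For these,
$\sH_A(F')=\Cech(F')\otimes_k\Lambda_A^{\oplus2}$, and $\Cech(F')$ has
finite-dimensional cohomology because $E$ is proper. The induced
filtration of $\sH_A(F)$ splits as a filtration of graded modules.
Up to homotopy, $\sH_A(F)$ is thus an iterated cone of finitely many
shifts of $\Lambda_A$. Since $u$ is a unit of degree one, a basis can be
chosen in degree zero. Compatibility with base change is clear from
\eqref{eq:H}.
\end{proof}

\subsection{An endomorphism with zero direct image}

Put $Q=\cO_E$. Then $R\pi_*Q=k(x)$ and
$\sH_A(Q)\simeq\Lambda_A^{\oplus2}$.

Let $\cW$ be the quotient of
$\cO_Y/U\cO_Y=(\cO_{B_0}[e]\oplus\tilde I)^\cL/(e^3,\fm^n)$ by the ideal
generated by $e^2$, $V_2e^{-2}$, and $\fm$. The image $\cW'$ of
$\tilde I^\cL$ gives an exact sequence of $\cO_Y$-modules
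$0\to\cW'\to\cW\to\cW''\to0$. It splits over $\cO_E$, and
\[
 \cW'=(V_1\otimes\cL^{-1})|_E\oplus V_1|_E,\qquad
 \cW''=\cO_E\oplus\cL|_E
\]
as $\cO_E$-modules. In both, $e$ maps the first summand to the second.
Consider the following zigzags in $\Db_E(Y)$:
\begin{gather}
 Q\longleftarrow\cW''\longrightarrow\cW'[1]\longleftarrow V_1|_E[1]
 \xleftarrow{\varphi_1}c^*(M_1|_C)[1]\longrightarrow Q[-4],
 \label{eq:zigzag-g}\\
 Q\xleftarrow{c^*p_0}c^*P\xrightarrow{c^*p_j}Q[2]\qquad(j=1,2).
 \label{eq:zigzag-chi}
\end{gather}
The second arrow of \eqref{eq:zigzag-g} is the connecting morphism.
The last comes from the morphism $M_1|_C\to\cO_C[-5]$ in $\Db(C)$
adjoint to $\theta$. The zigzags \eqref{eq:zigzag-chi} are defined on
$c^{-1}(V(\fm^n))\subset Y$, by the choice of $n$.

Each leftward arrow induces an isomorphism on $\RG$. This follows from
\eqref{eq:L-acyclic} for the first two, from Lemma~\ref{lem:bundles}(1)
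and the projection formula for $\varphi_1$, and from Lemma~\ref{lem:P}
for $c^*p_0$. Let $G_0\in\Ker(\pi_*)$ be the sum of their cones.

\begin{definition}\label{def:theta}
Let $g:Q\to Q[-4]$ and $\tilde\chi_j:Q\to Q[2]$ be the morphisms of
$\Db_E(Y)/\langle G_0\rangle$ given by \eqref{eq:zigzag-g} and
\eqref{eq:zigzag-chi}. Put
\[
 \vartheta=\tilde\chi_1[-2]\circ\tilde\chi_2[-4]\circ g:Q\longrightarrow Q.
\]
\end{definition}

\begin{proposition}\label{prop:theta}
We have $R\pi_*\vartheta=0$. For every twisting datum over $A$ with
parameter $t$, the functor $\sH_A$ kills $G_0$, and $\sH_A(\vartheta)$ is
left multiplication by $\pm t$ on $\Lambda_A^{\oplus2}$.
\end{proposition}

\begin{proof}
The morphism $R\pi_*g$ lies in $\Ext^{-4}(k(x),k(x))=0$. This proves the
first assertion.

All the objects of the zigzags are untwisted. Every arrow except the
connecting morphism is represented by a roof of untwisted complexes.
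By \eqref{eq:untwisted}, $\sH_A$ inverts the leftward arrows, and
$\sH_A(\tilde\chi_j)=\pm x_j^2$ by Lemmas~\ref{lem:chi} and~\ref{lem:P}.

The algebra $\cD_+$ acts on $\cW$ through $V_1$. It maps the summand
$\cO_E$ to $V_1|_E$ by multiplication, and kills the other three
summands. The splitting over $\cO_E$ commutes with the untwisted
differential. Hence the connecting map
$\sH_A(\cW'')\to\sH_A(\cW')[1]$ is the cup product with $\bar a_t|_E$.
The last two arrows of \eqref{eq:zigzag-g} carry this class to
$\theta(a_t)=\pm tu^{-4}$. So $\sH_A(g)=\pm tu^{-4}$.
Finally, $x_1^2x_2^2=u^4$.
\end{proof}

\section{Generators of the kernel}\label{sec:kernel}

\subsection{A solution in a valuation ring}

Let $R$ be the valuation ring of Hahn series $\sum_\gamma c_\gamma q^\gamma$,
with $c_\gamma\in k$ and well-ordered support in $\mathbb R_{\geq0}$.
Let $\fn$ be its maximal ideal and $L$ its fraction field.
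Make them into difference algebras by
$\sigma(q^\gamma)=q^{\sqrt2\gamma}$, so that $\sigma^2$ is the
substitution $q\mapsto q^2$.

\begin{lemma}\label{lem:solution}
Equation \eqref{eq:difference} has a nonzero solution $t\in qk[[q]]\subset\fn$.
\end{lemma}

\begin{proof}
Replace $t$ by $\varepsilon_2t$, put
$\varepsilon=\varepsilon_1\varepsilon_2$, and apply $\sigma^2$.
The equation becomes
\[
 t(q^2)=\varepsilon\bigl(t(q^4)-t(q^2)\bigr)^2+\bigl(t(q)-t(q^2)\bigr)^2.
\]
It holds for any fixed point of the self-map
\[
 t\longmapsto
 t(q^2)+\sqrt{t(q^2)-\varepsilon\bigl(t(q^4)-t(q^2)\bigr)^2}
\]
of $q+q^2k[[q]]$, where the square root has leading term $q$.
If two series agree modulo $q^i$, with $i\geq2$, their images agree
modulo $q^{2i-1}$. So the map is a contraction and has a fixed point.
\end{proof}

Fix this $t$, and a twisting datum over $R$ with parameter $t$ and
coefficients in $\cE_\fn$, as in Proposition~\ref{prop:datum}.
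The ring $\Lambda_L^0$ is a left and right Euclidean domain. Let $\Delta$
be its skew field of fractions. Denominators in $L$ can be cleared on
either side, so $\Delta$ is also the Ore skew field of fractions of
$\Lambda_R^0$. Put
\[
 \sH_\Delta(F)=\sH_R(F)\otimes_{\Lambda_R}\Delta[u^{\pm1}].
\]

\begin{proposition}\label{prop:kills}
The complex $\sH_\Delta(F)$ is acyclic for every $F\in\Ker(\pi_*)$.
\end{proposition}

\begin{proof}
Let $\delta\in\operatorname{Mat}_d(\Lambda_R^0)$ represent $\sH_R(F)$ as
in Lemma~\ref{lem:finite}. The twisting datum vanishes modulo $\fn$.
So the reduction of $\sH_R(F)$ is $\RG(Y,F)\otimes_S\Pi_k$, which is
acyclic. Hence the reduction $\bar\delta$ has rank $d/2$ over $k(z)$.

Choose $d/2$ columns of $\delta$ with independent reductions, and let
$\delta'$ be the matrix they form. Suppose that $\delta'v=0$ for a
nonzero vector $v$ over $\Delta$. Clearing denominators on the right,
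write $v=\sum_jz^jv_j$, a finite sum with $v_j\in R^{d/2}$.
Divide on the right by an entry of the $v_j$ of least valuation.
The new vector is still defined over $\Lambda_R^0$, and its reduction is
nonzero and killed by $\bar\delta'$. This is a contradiction.
So $\delta$ has rank at least $d/2$ over $\Delta$. Since $\delta^2=0$,
its kernel equals its image.
\end{proof}

\begin{corollary}\label{cor:local-ring}
The assignment $T\mapsto\vartheta$ embeds $k[T]_{(T)}$ in the
endomorphism algebra of $Q$ in $\Db_E(Y)/\Ker(\pi_*)$.
\end{corollary}

\begin{proof}
If $p\in k[T]$ has $p(0)\neq0$, then $R\pi_*p(\vartheta)=p(0)$ is
invertible. The cone of $p(\vartheta)$ then lies in $\Ker(\pi_*)$, so
$p(\vartheta)$ is invertible in the quotient. Thus the homomorphism is
defined. By Proposition~\ref{prop:kills}, $\sH_\Delta$ factors through
the quotient. It sends $p(\vartheta)$ to multiplication by $p(\pm t)$.
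This is nonzero for $p\neq0$, because $t$ is transcendental over $k$.
\end{proof}

\subsection{Solutions in sequences}

A difference algebra is \emph{finitely presented} if it is the quotient
of a polynomial ring $k[\sigma^jT_i\mid1\leq i\leq d,\ j\in\mathbb Z]$ by
the ideal generated by all shifts of finitely many polynomials.
Every difference algebra is a filtered colimit of finitely presented
ones.

We use the following theorem \cite[Theorem~7.1]{OPS}. Let $\bar k$ be an
algebraic closure of $k$. If a finite system of polynomial difference
equations with constant coefficients in $\bar k$ has a solution in a
nonzero difference $\bar k$-algebra, then it has a solution in the ring
of sequences $\bar k^{\mathbb Z}$. No assumption is made on the
cardinality of $\bar k$. In our terms:
\begin{equation}\label{eq:OPS}
 \parbox{0.8\textwidth}{every nonzero finitely presented difference
 algebra $A$ admits a homomorphism of $k$-algebras $\kappa:A\to\bar k$.}
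\end{equation}
The homomorphism $\kappa$ is not required to commute with $\sigma$.

\begin{proposition}\label{prop:no-generator}
For every $G\in\Ker(\pi_*)$, we have $\langle G\rangle\neq\Ker(\pi_*)$.
\end{proposition}

\begin{proof}
We may assume that $G_0$ is a summand of $G$. Represent $G$ by a bounded
complex killed by $\cN_i$, with $i\geq3$. Then $\sH(G)$ depends only on
the twisting datum of level $i$.

Write $L$ as a filtered colimit of finitely presented difference
algebras. The \v Cech complexes of Definition~\ref{def:datum} and their
cohomology commute with filtered colimits in $A$. So our datum of level
$i$ descends to a datum of level $i$ over a stage $A$, and we may assume
that its parameter $t$ is a unit of $A$. Let
$\delta\in\operatorname{Mat}_d(\Lambda^0_A)$ represent $\sH_A(G)$.

By Proposition~\ref{prop:kills}, $\delta$ has rank $d/2$ over $\Delta$.
Over the Euclidean domain $\Lambda_L^0$, its image is free, so its kernel
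is a free direct summand of rank $d/2$. After a change of basis,
\begin{equation}\label{eq:normal-form}
 \delta=\begin{pmatrix}0&\delta'\\0&0\end{pmatrix},
\end{equation}
where $\delta'$ is square and triangular with nonzero diagonal entries.
The change of basis and its inverse involve finitely many elements of
$L$ and finitely many identities. Passing to a later stage, we may
assume that \eqref{eq:normal-form} holds over $\Lambda_A^0$, and that in
each diagonal entry of $\delta'$ the coefficient of the lowest power of
$z$ is a unit of $A$. Now extend the datum of level $i$ to a twisting
datum over $A$ by Proposition~\ref{prop:datum}.

The algebra $A$ is nonzero, since it maps to $L$. Choose $\kappa$ as in
\eqref{eq:OPS}. Let $\Omega$ be the space of formal sums
$\sum_{j\gg-\infty}c_j\omega_j$ with $c_j\in\bar k$. It is a left
$\Lambda_A^0$-module through the $\bar k$-linear operators
\[
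 z\,\omega_j=\omega_{j+1},\qquad
 a\,\omega_j=\kappa(\sigma^{-j}a)\,\omega_j\quad(a\in A).
\]
An element of $\Lambda_A^0$ whose lowest coefficient is a unit acts
bijectively on $\Omega$, as one sees by solving for the coefficients in
increasing order. Thus $\delta'$ acts bijectively on $\Omega^{d/2}$.
The triangulated functor
\[
 \sH_\Omega(F)=\sH_A(F)\otimes_{\Lambda_A}\Omega[u^{\pm1}]
\]
therefore kills $G$, and factors through $\Db_E(Y)/\langle G\rangle$.

By Proposition~\ref{prop:theta}, $\vartheta$ acts on
$H^0\sH_\Omega(Q)=\Omega^{\oplus2}$ as $\pm t$. So $(\omega_0,0)$ is an
eigenvector, with eigenvalue $\lambda=\pm\kappa(t)\neq0$.
Let $p$ be the minimal polynomial of $\lambda$ over $k$.
Then $p(\vartheta)$ is not invertible in $\Db_E(Y)/\langle G\rangle$.
But $R\pi_*p(\vartheta)=p(0)$ is invertible. The cone of $p(\vartheta)$
is an object of $\Ker(\pi_*)$ outside $\langle G\rangle$.
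\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:quotient}}

\begin{lemma}\label{lem:count}
Let $\cT$ be a $k$-linear triangulated category whose Hom spaces have at
most countable dimension. Let $\mathcal S$ be the thick subcategory
generated by a set $\Sigma$ of objects. Then the Hom spaces of
$\cT/\mathcal S$ have dimension at most $\max(|\Sigma|,\aleph_0)$.
\end{lemma}

\begin{proof}
Every roof involves only a finitely generated thick subcategory.
It therefore suffices to treat $\mathcal S=\langle G\rangle$.
Given $F\in\cT$, construct $F=F_0\to F_1\to\cdots$ by taking the cone of
one morphism $G[j]\to F_i$ at each step. By enumerating bases, we can
arrange that every morphism $G[j]\to F_i$ becomes zero at a later stage.
Then $\operatorname*{colim}_i\Hom(G',F_i)=0$ for all $G'\in\mathcal S$.
If $F\to F'$ has cone in $\mathcal S$, it follows that some $F\to F_i$
factors through $F'$. Hence, for every $F''$, the space
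$\operatorname*{colim}_i\Hom_\cT(F'',F_i)$ surjects onto
$\Hom_{\cT/\mathcal S}(F'',F)$.
\end{proof}

By resolution of singularities, $X_0$ has a projective compactification
$X$ that is smooth outside $x$. Gluing $Y$ to $X\setminus\{x\}$ gives a
resolution $\bar\pi:\bar Y\to X$. Under $\Db_E(\bar Y)\simeq\Db_E(Y)$,
its kernel is $\Ker(\pi_*)$.

Let $\pi':Y'\to X$ be any other resolution. Choose a resolution
$\pi'':Y''\to X$ with morphisms $\rho:Y''\to\bar Y$ and $\rho':Y''\to Y'$
over $X$. Since $\bar Y$ and $Y'$ are smooth, $L\rho^*$ and $L\rho'^*$
preserve boundedness, and $R\rho_*L\rho^*\simeq\mathrm{id}$ and
$R\rho'_*L\rho'^*\simeq\mathrm{id}$.

\begin{proof}[Proof of Theorem~\ref{thm:quotient}]
The kernel of $R\bar\pi_*$ is contained in $\Db_E(\bar Y)$. So
$\Db_E(Y)/\Ker(\pi_*)$ is a full subcategory of $\cQ(\bar\pi)$.
For $\bar\pi$, the theorem now follows from
Proposition~\ref{prop:theta} and Corollary~\ref{cor:local-ring}.
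The cone of $L\rho^*R\rho_*F\to F$ is killed by $R\rho_*$. Hence
$L\rho^*$ and $R\rho_*$ induce inverse equivalences between
$\cQ(\bar\pi)$ and $\cQ(\pi'')$, compatible with the functors to
$\Db(X)$. The same applies to $\rho'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $\Sigma$ generate $\Ker(\bar\pi_*)$. By
Proposition~\ref{prop:no-generator}, applied to a direct sum, $\Sigma$ is
infinite. The elements $(1-\lambda T)^{-1}$, for $\lambda\in k$, are
linearly independent in $k[T]_{(T)}$. So
Corollary~\ref{cor:local-ring} and Lemma~\ref{lem:count} give
$|\Sigma|\geq|k|$.

Now let $\Sigma'$ generate $\Ker(\pi'_*)$. The category $\Db(Y'')$ is
generated by one object $F_0$ \cite[Theorem~3.1.1]{BVdB}.
The cone $F_1$ of $L\rho'^*R\rho'_*F_0\to F_0$ generates $\Ker(\rho'_*)$,
since it is the image of $F_0$ under the projection onto this
semiorthogonal component. Thus $L\rho'^*\Sigma'$ and $F_1$ generate
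$\Ker(\pi''_*)$. The functor $R\rho_*$ maps $\Ker(\pi''_*)$ onto
$\Ker(\bar\pi_*)$. So the latter has a generating set of cardinality at
most $|\Sigma'|+1$, and $|\Sigma'|\geq|k|$.
\end{proof}

\section{The size of the quotient}\label{sec:consequences}

\subsection{Homotopy finiteness and base change}

Recall that a dg category is homotopically finitely presented if it is
Morita equivalent to a retract of a finite cell dg algebra
\cite[Definition~1.3]{Efimov}. Equivalently, it is compact among dg
categories up to Morita equivalence \cite{TV}.

\begin{corollary}\label{cor:size}
Suppose that $k$ is uncountable, and let $\pi:Y\to X$ be any resolution
of the variety of Theorem~\ref{thm:main}.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There is no faithful $k$-linear functor from $\cQ(\pi)$ to
$\Db(X')$, for any $k$-scheme $X'$ of finite type.
\item The dg quotient $\cQ(\pi)$ is not homotopically finitely presented.
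\item If $\pi$ is obtained by base change from a resolution $\pi_0$ over
a countable subfield, then the base changes of the objects of
$\Ker(\pi_{0*})$ do not generate $\Ker(\pi_*)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:quotient}, $\End_{\cQ(\pi)}(Q)$ has uncountable
dimension. Hom spaces in $\Db(X')$ have at most countable dimension.
So do Hom spaces between perfect modules over a retract of a finite cell
algebra. This proves (1) and (2). For (3), the category
$\Ker(\pi_{0*})$ has countably many isomorphism classes, and
Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}\label{rem:positive}
If the localization conjecture holds for a resolution $\pi:Y\to X$, then
$\Ker(\pi_*)$ has a single generator. Indeed, $\Db(X)$ is then the
filtered colimit of the dg quotients $\Db(Y)/\langle G\rangle$, for
$G\in\Ker(\pi_*)$. Both $\Db(X)$ and $\Db(Y)$ are homotopically finitely
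presented \cite[Theorem~1.4]{Efimov}. By compactness of the first, its
identity lifts to some stage, up to Morita equivalence. By compactness of
the second, the projection $\Db(Y)\to\Db(Y)/\langle G\rangle$ factors
through $R\pi_*$ once $G$ is large enough. Then
$\Ker(\pi_*)=\langle G\rangle$.
\end{remark}

\begin{example}\label{ex:pencil}
Over an uncountable field, a single pencil already escapes every
countable set of generators. Represent $\vartheta$ by a roof
$Q\xleftarrow{h_0}Q'\xrightarrow{h_1}Q$ in $\Db_E(Y)$, and put
\[
 F_\lambda=\cone(h_0-\lambda h_1)\in\Ker(\pi_*)\qquad(\lambda\in k).
\]
A countably generated thick subcategory
$\mathcal S\subset\Ker(\pi_*)$ contains $F_\lambda$ for only countably
many $\lambda$. To see this, add $\cone(h_0)$ to the generators.
If $F_\lambda\in\mathcal S$, then $1-\lambda h_1h_0^{-1}$ is invertible
in $\Db_E(Y)/\mathcal S$. These inverses are linearly independent by
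Corollary~\ref{cor:local-ring}, and Lemma~\ref{lem:count} applies.
\end{example}

\subsection{Further directions}

By Remark~\ref{rem:positive} and \cite{SS,klt}, an example as in
Theorem~\ref{thm:main} has dimension at least four and is not of klt
type. We do not know whether one exists in dimension four.

We also do not know whether Remark~\ref{rem:positive} has a converse,
that is, whether a resolution with finitely generated kernel always
satisfies the localization conjecture. Our argument uses that
$\vartheta$ is not nilpotent. It gives no information about a
resolution for which every endomorphism killed by $R\pi_*$ becomes
nilpotent in the quotient.

\end{document}
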